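# Global controllability and stabilization of the Boussinesq system with no-slip walls by the temperature of an arbitrarily small part of the boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Boussinesq system in an arbitrary smooth bounded domain of dimension two or three. The fluid adheres to the whole boundary, and no control enters the fluid equation. The only control is the temperature of an arbitrarily small open part of the wall. We prove that this control steers any initial state, in any time, arbitrarily close to any target, with finitely many coordinates matched exactly. Given any equilibrium, it also steers any initial state onto an uncontrolled trajectory that converges to that equilibrium at a prescribed exponential rate. The size of the data, the viscosity, the diffusivity and the topology of the domain are unrestricted, and the controlled solutions are smooth. The proof uses three boundary layers in succession. They convert wall temperature into slip on the controlled part, slip into flow through that part, and such flow into slip on the entire wall.

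## 1. Introduction.

### 1.1. The Boussinesq equations with a controlled wall temperature.

Let $\Omega\subset\mathbb R^d$, $d=2,3$, be a bounded connected open set with $C^\infty$ boundary $\Gamma$. Let $\widetilde\Gamma$ be any nonempty open subset of $\Gamma$. We study the velocity $y$, temperature $\theta$ and pressure $\pi$ governed by

$$
\begin{aligned}
y_t-\nu\Delta y+y\cdot\nabla y+\nabla\pi&=\theta\mathbf e+f,\qquad \operatorname{div}y=0,\\
\theta_t-\kappa\Delta\theta+y\cdot\nabla\theta&=g
\end{aligned}
\qquad\text{in }\Omega, \tag{1.1}
$$

$$
y=0,\quad \theta=\theta_b+v\quad\text{on }\Gamma,\qquad (y,\theta)|_{t=0}=Z^{\rm in}. \tag{1.2}
$$

Here $\nu,\kappa>0$, and $\mathbf e\ne0$ is the constant buoyancy vector. The force $f$, heat source $g$ and background wall temperature $\theta_b$ are smooth, independent of time, and of any size. An *admissible control* is a scalar function $v\in C_c^\infty((0,T)\times\widetilde\Gamma)$. A solution with $v=0$ is called *free*.

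**Notation.** We write $Z=(y,\theta)$. The norm and inner product of $L^2(\Omega)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. The distance to $\Gamma$ is $\varrho$, and $n=\nabla\varrho$ is the **inward** normal. The normal and tangential parts of a vector $U$ are $U^n=U\cdot n$ and $U^{\tan}$.

**Motivation: why the wall temperature alone?** Lasiecka, Priyasad and Triggiani [1] stabilize (1.1) near an unstable equilibrium. They use $v$ together with a force of $d-1$ components acting in a collar of $\widetilde\Gamma$. The aim behind their work is to suppress turbulence with as few controls as possible. Two restrictions separate their theorem from that aim. A force must act inside the fluid, whereas the natural actuator for convection is a heated wall [4]. Also, the initial state must already be near the equilibrium. We remove both restrictions, using open-loop controls.

### 1.2. Stationary solutions.

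An *equilibrium* $Z_e$ is a smooth time-independent free solution. It need not be unique or stable. Since $\theta_b$ is arbitrary, the conductive state of a container heated from below is included, at every Rayleigh number.

### 1.3. Helmholtz projection and strong solutions.

Let $P$ be the Helmholtz projection and $A=-P\Delta$ the Stokes operator. The state space is

$$X=V\times L^2(\Omega),\qquad V=\{y\in H_0^1(\Omega)^d:\operatorname{div}y=0\}.$$

We use the following classical facts (see [22] for the methods).

**(W1)** Data in a bounded subset of $X$ have unique strong free solutions on a common time interval, and these are smooth for $t>0$. With smooth Dirichlet data of zero total flux, a solution that is smooth near the initial time continues smoothly as long as $\|y\|_{H^1}$ stays bounded. It depends smoothly on parameters.

**(W2)** Linearize (1.1) at a smooth solution. Take smooth sources and smooth Dirichlet data of zero total flux, all vanishing near the initial time. Then there is a unique smooth solution vanishing near that time.

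We also use Hardy's inequality, $\|r/\varrho\|\le C_H\|\nabla r\|$ for $r\in H_0^1$.

## 2. Main results.

### 2.1. Orientation.

The results cannot come from the linearized system. Suppose that $\Omega\subset\mathbb R^3$ is a ball centered at the origin and $f=g=\theta_b=0$. There are Stokes eigenfunctions of the form $\psi(|x|)\,\mathbf e\times x$. In the linearization at rest, no temperature field affects these modes. Our controls instead oscillate rapidly and act through the averages of the quadratic terms.

### 2.2. Global controllability in arbitrary time.

**Theorem 2.1.** *Let $T>0$, $\eta>0$ and $Z^{\rm in},Z^{\rm fin}\in X$. Let $Q$ be a bounded projection of finite rank on $X$. There is an admissible control such that (1.1)–(1.2) has a strong solution on $[0,T]$, smooth for $t>0$, with*

$$\|Z(T)-Z^{\rm fin}\|_X<\eta,\qquad QZ(T)=QZ^{\rm fin}.$$

### 2.3. Global open-loop stabilization of every equilibrium.

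**Theorem 2.2.** *Let $Z_e$ be any equilibrium, and let $T>0$, $\gamma>0$ and $Z^{\rm in}\in X$. There is an admissible control, extended by zero for $t\ge T$, such that the solution is smooth for all $t>0$ and*

$$\|Z(t)-Z_e\|_X\le Ce^{-\gamma t},\qquad t\ge0,$$

*where $C$ depends on the data.*

**Remark 2.1.** The control vanishes near $t=0$. Both theorems therefore extend to rougher data whose free solution becomes smooth instantly, such as $L^2$ data when $d=2$.

### 2.4. Comparison with the literature.

1. *Stabilization.* The feedback theorems of [1], [3], and of [2] for the Navier–Stokes equations, are local and act mechanically on the fluid.

2. *Local controllability with fewer controls.* Guerrero [5] proved local exact controllability with interior controls in both equations. Carreño [6] and Hernández-Santamaría [7] reduce the number of components. Their data are small, and a velocity control remains when $d=3$.

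3. *Global controllability through the temperature.* The closest results are those of Nersesyan and Rissel [8] on the two-dimensional torus, and of Rissel [9] in a two-dimensional channel with slip walls. Both use an interior heat source in a strip. Theorem 2.1 allows any smooth domain, dimension three, no-slip walls and a boundary control of arbitrarily small support.

4. *The no-slip condition.* With velocity controls, global results are known when the whole boundary is controlled [11], under Navier slip conditions [10], [12], [14], and in a rectangle with an additional small force [13]. For no-slip walls, the question is a well-known problem of J.-L. Lions, discussed in [8], [13]. We know of no published result that supplies this part of the argument, so Sections 6 and 7 prove what is needed.

5. *Borrowed ideas.* The three mean flows used below are classical in fluid mechanics. They are the moving flame effect [17], pumping by a wave on a wall [18], and Rayleigh streaming [19]; see [20] for formal expansions of vibrating layers. Section 7 follows the return method of Coron [10] and Glass [15]. Enlarging the set of controls by oscillation, and obtaining exact projections by a topological argument, follow Agrachev–Sarychev and Shirikyan [16]. Spreading a layer over many scales so that Hardy's inequality applies is the idea of Hopf's extension (see [22]). The sine–cosine pairs in Section 6 are Nash's device [21].

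6. *What is not claimed.* The controls are large and take both signs, and we give no bound on their cost. We do not prove exact controllability in finite time or construct a feedback law. Thus Theorem 2.2 does not contain the feedback theorem of [1].

## 3. Beginning of the proof of Theorem 2.1: relaxed boundary conditions and layer expansions.

### 3.1. Four classes of solutions.

Fix an interval $I=[t_0,T]$ and a closed finite-dimensional ball $\mathcal K$ of parameters $\xi$. A small coordinate disc $\Gamma_0\subset\widetilde\Gamma$ will be chosen in Section 4. All functions below are smooth in $\xi$, and all supports and estimates are uniform in $\xi$.

A *family* is a smooth function $Z$ on $\mathcal K\times I\times\overline\Omega$ that solves (1.1) for each $\xi$. A function is *transient* if it vanishes near both endpoints of $I$. A boundary function is *localized* if it is transient and vanishes outside a compact subset of $\Gamma_0$.

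We define four classes of families. In each of them, $\theta|_\Gamma-\theta_b$ is localized.

- $\mathcal C_0$: $y|_\Gamma=0$.
- $\mathcal C_1$: $y|_\Gamma$ is localized and tangential.
- $\mathcal C_2$: $y|_\Gamma$ is localized.
- $\mathcal C_3$: $y|_\Gamma-\nabla_\Gamma\beta$ is localized for some transient scalar $\beta$.

A family $Z$ is *approximable* by a class if, for every $\eta>0$, that class contains a family $Z'$ with $Z'=Z$ near $t_0$ and $\|Z'(T)-Z(T)\|_X<\eta$. This relation is transitive. Sections 4–6 show that each class is approximable by the preceding one. Section 7 proves controllability in $\mathcal C_3$.

### 3.2. From approximate to exact solutions.

For smooth $Z^a=(y^a,\theta^a)$ with $\operatorname{div}y^a=0$, consider

$$
\begin{aligned}
r_t-\nu\Delta r+y^a\cdot\nabla r+r\cdot\nabla y^a+\nabla q&=\sigma\mathbf e+F_1,\qquad\operatorname{div}r=0,\\
\sigma_t-\kappa\Delta\sigma+y^a\cdot\nabla\sigma+r\cdot\nabla\theta^a&=F_2,
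\end{aligned}\tag{3.1}
$$

with zero initial and boundary data. The stability estimate we need is

$$\|(r,\sigma)\|_{L^2(I\times\Omega)}\le\Lambda\|F\|_{L^2(I\times\Omega)},\qquad F=(F_1,F_2). \tag{3.2}$$

**Lemma 3.1.** *Assume (3.2) and $\|Z^a\|_{L^\infty(I;W^{1,\infty})}\le\Lambda$, with $\Lambda\ge1$. Suppose that $Z^a$ solves (1.1) up to a smooth residual $R$ that vanishes near $t_0$, and that $\|R\|_{L^2}\le c_0\Lambda^{-6}$. Then there is a family $Z$ with the same boundary values as $Z^a$, equal to it near $t_0$, such that*

$$\|Z(T)-Z^a(T)\|_X\le C\Lambda^3\|R\|_{L^2}.$$

*The constants $c_0,C>0$ do not depend on $Z^a$.*

*Proof.* Let $\mathcal X=L^2(I;H^2)\cap H^1(I;L^2)$ and $w=(r,\sigma)$. Maximal regularity for the Stokes and heat equations gives
$$\|w\|_{\mathcal X}\le C\|F\|_{L^2}+C\Lambda\|w\|_{L^2H^1}.$$
Interpolation and (3.2) yield $\|w\|_{\mathcal X}\le C\Lambda^3\|F\|_{L^2}$.

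The difference $w=Z-Z^a$ must solve (3.1) with $F=-R-r\cdot\nabla w$. The last term is bounded and bilinear from $\mathcal X\times\mathcal X$ to $L^2$. The contraction principle therefore applies in a ball of radius $C\Lambda^3\|R\|_{L^2}$. Finally $\mathcal X\subset C(I;H^1)$, and smoothness follows from (W1). ∎

**Remark 3.1.** Perturb the boundary data of a fixed family by a transient function of zero flux that is small in $C^4$. Then there is a family with the new data and a nearby final state. To see this, extend the perturbation by the stationary Stokes and Laplace problems and apply Lemma 3.1. Gronwall's inequality supplies $\Lambda$.

### 3.3. Formal solutions.

A *profile* is a smooth function $U(\xi,t,x',s,z)$ of $x'\in\Gamma$, $s\in\mathbb T=\mathbb R/2\pi\mathbb Z$ and $z\ge0$, rapidly decreasing in $z$ with all its derivatives. Its mean in $s$ is $\langle U\rangle$, and $U^\sharp=U-\langle U\rangle$. We write $U(0)$ for its value at $z=0$.

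We evaluate profiles at the boundary point $x'$ nearest to $x$ and at

$$s=ct/\varepsilon^2+\phi(x')/\varepsilon,\qquad z=\varrho(x)/\varepsilon,$$

and multiply by a fixed cutoff equal to one near $\Gamma$. Here $c>0$, and $\tau=\nabla_\Gamma\phi$ is either of unit length or identically zero. The operator $\varepsilon\nabla$ then acts as

$$\nabla_\varepsilon=n\partial_z+M(x',\varepsilon z)(\tau\partial_s+\varepsilon\nabla_\Gamma),$$

where $M$ is a smooth endomorphism of the tangent space and $M(x',0)=\mathrm{Id}$. Its leading part is $D=\tau\partial_s+n\partial_z$.

A *formal solution* is a series in powers of $\varepsilon^{1/2}$,

$$y^\varepsilon=y^o+\varepsilon^{-1}U,\qquad\theta^\varepsilon=\theta^o+\varepsilon^{-3}\Theta,\qquad\pi^\varepsilon=\pi^o+\varepsilon^{-2}\Pi. \tag{3.3}$$

The outer part $Z^o=(y^o,\theta^o)$ must solve (1.1) to every order. The profiles $(U,\Theta,\Pi)=\sum_j\varepsilon^j(U_j,\Theta_j,\Pi_j)$ must solve

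$$
\begin{aligned}
&\mathcal D_\nu U+(\varepsilon y^o+U)\cdot\nabla_\varepsilon U+\varepsilon^2U\cdot\nabla y^o+\nabla_\varepsilon\Pi=\Theta\mathbf e,\qquad\nabla_\varepsilon\cdot U=0,\\
&\mathcal D_\kappa\Theta+(\varepsilon y^o+U)\cdot\nabla_\varepsilon\Theta+\varepsilon^4U\cdot\nabla\theta^o=0,
\end{aligned}\tag{3.4}
$$

where $\mathcal D_\nu=c\partial_s+\varepsilon^2\partial_t-\nu\nabla_\varepsilon\cdot\nabla_\varepsilon$. In (3.4), $M$ and the outer terms are replaced by their Taylor series in $\varrho=\varepsilon z$.

The divergence equation and decay in $z$ determine $\langle U_j^n\rangle$ from the $U_k$ with $k<j$. Moreover,

$$\int_\Gamma\langle U_j^n\rangle(0)=0. \tag{3.5}$$

Indeed, the divergence of $\sum_{k\le j}\varepsilon^k\langle U_k\rangle$ is $o(\varepsilon^j)$ in $L^1(\Omega)$, so every coefficient of its boundary flux vanishes. When $\phi=0$, both statements hold for each $s$, without averaging.

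When $|\tau|=1$, the basic cell problems are

$$
\begin{aligned}
c\partial_sU-\nu D^2U+D\Pi&=F_1,\quad D\cdot U=F_0,& U^\sharp(0)&=0,\\
c\partial_s\Theta-\kappa D^2\Theta&=F_2,&\Theta^\sharp(0)&=0.
\end{aligned}\tag{3.6}
$$

They are uniquely solvable among profiles (Appendix A). No boundary condition is imposed on the means, which are fixed by decay.

**Lemma 3.2.** *Let $Z$ be a family. Take a formal solution with transient profiles, with $y^\varepsilon=O(\varepsilon^{-1})$ and $\theta^\varepsilon=O(\varepsilon^{-5/2})$. Assume that $Z^o=Z$ near $t_0$, that $Z^o=Z+O(\varepsilon^{1/2})$ near $T$, and that the velocity trace has zero flux at each order.*

*Truncate (3.3) at order $\varepsilon^N$, with $N$ large and fixed. Remove the remaining divergence by a stationary Stokes problem with zero boundary data, and call the result $Z^a$.*

*If (3.2) holds with a constant independent of $\varepsilon$, then for small $\varepsilon$ there are families with the trace of $Z^a$, equal to $Z$ near $t_0$, whose final states tend to $Z(T)$.*

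*Proof.* Each derivative costs at most $\varepsilon^{-2}$. Hence the divergence correction in $C^1(I;H^3)$ and the residual in $L^2$ are $O(\varepsilon^{N-N_0})$, with $N_0$ independent of $N$. Both vanish near $t_0$. Take $N>N_0+24$ and apply Lemma 3.1 with $\Lambda=\varepsilon^{-4}$. ∎

## 4. Critical step: travelling thermal waves produce any localized slip.

**Theorem 4.1.** *Every family in $\mathcal C_1$ is approximable by $\mathcal C_0$.*

### 4.1. The slip of one wave.

Let $|\tau|=1$ and $b=n\times\tau$, and write $\mathbf e=e_\tau\tau+e_nn+e_bb$. Terms containing $b$ are omitted when $d=2$. Put

$$\lambda=(1+ic/\kappa)^{1/2},\qquad\mu=(1+ic/\nu)^{1/2},\qquad\zeta=\lambda e_\tau+ie_n,$$

with both roots in the first quadrant. Define $G$ by
$$(\partial_z+1)(\partial_z+\mu)G=e^{-\lambda z},\qquad G(0)=G'(0)=0,$$
and set

$$
\Theta_*=\operatorname{Re}e^{is-\lambda z},\qquad
U_*=\operatorname{Re}\frac{e^{is}\big[\zeta(G'\tau-iGn)+(\lambda+1)e_b(G'+G)b\big]}{\nu(\lambda+\mu)(\lambda+1)}. \tag{4.1}
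$$

With a suitable pressure, these satisfy

$$c\partial_s\Theta_*=\kappa D^2\Theta_*,\quad c\partial_sU_*-\nu D^2U_*+D\Pi_*=\Theta_*\mathbf e,\quad D\cdot U_*=0,\quad U_*(0)=0.$$

Indeed, the curl of the momentum equation in the $(s,z)$ plane reduces to
$$(\partial_z^2-\mu^2)(\partial_z^2-1)G=(\lambda+\mu)(\lambda+1)e^{-\lambda z}.$$
Its $b$ component reduces to $(\partial_z^2-\mu^2)(G'+G)=-(\lambda+\mu)e^{-\lambda z}$.

Define the tangent vector

$$S(c,\tau)=\frac1\nu\int_0^\infty\langle U_*^nU_*^{\tan}\rangle\,dz-\frac{\mathbf e^{\tan}}{2\nu\kappa}\int_0^\infty z^2\langle U_*^n\Theta_*\rangle\,dz. \tag{4.2}$$

A wave of amplitude $a$ will produce the slip $a^2S$. Since $a^2\ge0$, linear spanning is not enough. We need the following fact, proved in Appendix B.

**Lemma 4.2.** *At every point of $\Gamma$, and for all $\nu,\kappa>0$, the convex cone generated by the vectors $S(c,\tau)$ is the whole tangent space.*

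Fix $x_0\in\widetilde\Gamma$. Choose finitely many pairs $(c_i,\tau_i)$ such that the $S(c_i,\tau_i)$, and also the $\tau_i$, generate the tangent space at $x_0$ as a cone. Extend each $\tau_i$ near $x_0$ as a unit field $\nabla_\Gamma\phi_i$, with $\phi_i$ a signed geodesic distance.

Let $(E_i)$ denote either $(S(c_i,\tau_i))$ or $(\tau_i)$. At $x_0$ these vectors span and satisfy a linear relation with positive coefficients. On a sufficiently small disc $\Gamma_0\ni x_0$ they still span, and $\sum\alpha_iE_i=0$ with smooth $\alpha_i>0$. This fixes $\Gamma_0$.

Every localized tangent field $E$ can now be written as

$$E=\sum_ia_i^2E_i,\qquad a_i\text{ smooth and localized}. \tag{4.3}$$

To see this, write $E=\sum\beta_iE_i$ with localized $\beta_i$. Take a localized cutoff $\chi$ equal to one on their supports, and put $a_i=\chi(\beta_i+C\alpha_i)^{1/2}$ with $C$ large.

### 4.2. Proof of Theorem 4.1.

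Let $Z\in\mathcal C_1$, let $a$ be localized, and let $S=S(c_i,\tau_i)$. By (4.3) and transitivity, it suffices to approximate $Z$ by families in $\mathcal C_1$ with velocity trace $y|_\Gamma-a^2S$.

*Step 1: the expansion.* Indices run over half-integers. We start with

$$Z^o=Z+\sum_{j\ge1/2}\varepsilon^jZ_j,\qquad U_0=\Theta_0=\Pi_0=0,\qquad(U,\Theta,\Pi)_{1/2}=a(U_*,\Theta_*,\Pi_*).$$

At order $j\ge1$, (3.4) has the form (3.6), with $\Theta_j\mathbf e$ included in $F_1$. The other sources involve only earlier profiles and outer terms of index at most $j-3/2$. We solve first for $\Theta_j$ and then for $(U_j,\Pi_j)$.

If $j>1$, we next determine $Z_{j-1}$. It solves (1.1) linearized at $Z$, with sources made of earlier outer terms and with

$$y_{j-1}|_\Gamma=-\langle U_j\rangle(0),\qquad\theta_{j-1}|_\Gamma=0.$$

This is possible by (3.5) and (W2), which completes the induction.

Every term of (3.4) contains a profile, so all profiles are supported in $\operatorname{supp}a$. The temperature trace therefore changes only by a localized function. The velocity trace is exactly $y|_\Gamma+\langle U_1\rangle(0)$.

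The mean equations at order one are $\langle U_1^n\rangle=0$ and

$$\kappa\partial_z\langle\Theta_1\rangle=a^2\langle U_*^n\Theta_*\rangle,\qquad
\nu\partial_z^2\langle U_1^{\tan}\rangle=a^2\partial_z\langle U_*^nU_*^{\tan}\rangle-\langle\Theta_1\rangle\mathbf e^{\tan}.$$

Multiplying the second by $z$ and integrating gives $\langle U_1\rangle(0)=-a^2S$, as required.

*Step 2: estimates in the layer.* It remains to prove (3.2) uniformly in $\varepsilon$. The usual energy estimate fails because $\theta^a$ has size $\varepsilon^{-5/2}$. We instead measure $r$ in $H^1$ and $\sigma$ in $H^{-1}$.

Let $\mathsf w=(1+\varrho/\varepsilon)^{-3}$ in a fixed collar of $\Gamma$, and $\mathsf w=0$ elsewhere. Then $Z^a$ is the sum of a term bounded in $W^{1,\infty}$ and a layer $(y^L,\theta^L)$ with

$$|y^L|+\varepsilon|\nabla y^L|+\varepsilon^2|\theta^L|\le C\varepsilon^{-1/2}\mathsf w^2.$$

Put $[u]=\|u\|^{1/2}\|u\|_{H^1}^{1/2}$. We have

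$$
\begin{aligned}
&\|\mathsf wu\|\le C\varepsilon^{1/2}[u],\\
&\|\mathsf wu\|\le C\varepsilon\|u\|_{H^1},\quad\|\mathsf wu\|\le C\varepsilon^{3/2}[\nabla u]&&\text{if }u|_\Gamma=0,\\
&\|\mathsf wu\|\le C\varepsilon^2\|u\|_{H^2}&&\text{if }u=\partial_nu=0\text{ on }\Gamma.
\end{aligned}\tag{4.4}
$$

Indeed, use the trace inequality and integrate along normals. In the four cases, the $L^2$ norm of $u$ on $\{\varrho=\ell\}$ is bounded by $C[u]$, $C\ell^{1/2}\|u\|_{H^1}$, $C\ell[\nabla u]$ and $C\ell^{3/2}\|u\|_{H^2}$, respectively. Integrating the squares against $\mathsf w^2\,d\ell$ gives (4.4).

*Step 3: stability.* By (4.4), $\|y^a\cdot\nabla r+r\cdot\nabla y^a\|\le C[\nabla r]$. Testing the first equation of (3.1) with $Ar$ gives

$$\tfrac12\tfrac d{dt}\|\nabla r\|^2+\nu\|Ar\|^2\le\big(C[\nabla r]+|\mathbf e|\|\sigma\|+\|F_1\|\big)\|Ar\|.$$

Let $-\Delta\varphi=\sigma$ with $\varphi|_\Gamma=0$. Testing the second equation with $\varphi$ gives

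$$\tfrac12\tfrac d{dt}\|\nabla\varphi\|^2+\kappa\|\sigma\|^2=(\sigma y^a+\theta^ar,\nabla\varphi)+(F_2,\varphi).$$

By (4.4), $|(\sigma y^a,\nabla\varphi)|\le C\|\sigma\|[\nabla\varphi]$. For the term containing $\theta^L$, note that on $\Gamma$ we have $(\nabla\varphi)^{\tan}=0$ and $\partial_nr^n=\operatorname{div}r=0$. Hence

$$
\begin{aligned}
|(\theta^Lr,\nabla\varphi)|&\le C\varepsilon^{-5/2}\big(\|\mathsf wr\|\,\|\mathsf w(\nabla\varphi)^{\tan}\|+\|\mathsf wr^n\|\,\|\mathsf w\nabla\varphi\|\big)\\
&\le C\big([\nabla r]\|\sigma\|+\|Ar\|[\nabla\varphi]\big).
\end{aligned}
$$

The powers of $\varepsilon$ cancel exactly.

Set $\mathsf E=\|\nabla r\|^2+C_1\|\nabla\varphi\|^2$ and $\mathsf D=\|Ar\|^2+\|\sigma\|^2$. Choose $C_1$ large enough to absorb $|\mathbf e|\|\sigma\|\|Ar\|$. Since $[\nabla r]+[\nabla\varphi]\le C\mathsf E^{1/4}\mathsf D^{1/4}$, we obtain

$$\mathsf E'+c_1\mathsf D\le C\mathsf E^{1/4}\mathsf D^{3/4}+C\|F\|^2$$

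for some $c_1>0$. The inequalities of Young and Gronwall give (3.2) uniformly in $\varepsilon$. Lemma 3.2 concludes the proof. ∎

## 5. Tangential waves produce any localized flow through the wall.

**Theorem 5.1.** *Every family in $\mathcal C_2$ is approximable by $\mathcal C_1$.*

**Orientation.** A tangential wave drives a thin jet along the wall. Where the flux of the jet varies, fluid enters or leaves the layer, so the interior flow sees a permeable wall. A stable layer carries only a small flux. However, the threshold does not depend on the flow being approximated, so the construction can be repeated.

In this section $c=1$.

**Lemma 5.2.** *There are $a_*>0$ and $q_0\ne0$, depending only on $\Omega,\nu,\kappa$, and solutions $(\mathcal U_a,\mathcal P_a)$ of*

$$\partial_s\mathcal U-\nu D^2\mathcal U+\mathcal U\cdot D\mathcal U+D\mathcal P=0,\qquad D\cdot\mathcal U=0,\qquad\mathcal U^n(0)=0.$$

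*They are rapidly decreasing, depend smoothly on $a\in[-a_*,a_*]$, vanish for $a=0$, and satisfy*

$$\int_0^\infty\langle\mathcal U_a\rangle\,dz=q_0a^2\tau,\qquad C_H\sup z|\mathcal U_a|\le\nu/4. \tag{5.1}$$

*The problems (3.6) remain uniquely solvable, smoothly in $a$, after $\mathcal U_a\cdot DU+U\cdot D\mathcal U_a$ and $\mathcal U_a\cdot D\Theta$ are added to their respective left sides.*

*Proof.* Let $\psi=e^{-z}-e^{-\mu z}$ and $U^{\rm lin}=\operatorname{Re}[e^{is}(\psi'\tau-i\psi n)]$. This field solves the linear problem. With the notation of Appendix A, we solve

$$\mathcal U=aU^{\rm lin}-\mathcal R(\mathcal U\cdot D\mathcal U)$$

in $H^2_3$ by the implicit function theorem, among fields with no $b$ component. For $m\ge2$ and $k\ge3$, the last term maps $H^m_k$ into $H^{m+1}_{2k-2}$. By iteration, $\mathcal U$ depends smoothly on $a$ in every $H^m_k$. The perturbed linear problems are solved by a Neumann series in $H^2_3$ and the same iteration.

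The mean equation gives $\nu\partial_z\langle\mathcal U^{\tan}\rangle=\langle\mathcal U^n\mathcal U^{\tan}\rangle$. The flux is therefore $(q_0a^2+O(a^3))\tau$, where

$$
q_0=\frac1{2\nu}\operatorname{Im}\int_0^\infty z\psi'\bar\psi\,dz
=\frac1{2\nu}\operatorname{Im}\Big[\frac{\mu-1}{(\mu+1)^2}-\frac{\mu}{4\mu_1^2}\Big]
=-\frac{3\mu_2(\mu_1-1)}{8\nu\mu_1^2(\mu_1+1)}.
$$

Here $\mu=\mu_1+i\mu_2$, with $\mu_1^2-\mu_2^2=1$ and $\mu_2>0$. Thus $q_0\neq0$. A smooth change of the parameter $a$ removes the $O(a^3)$ term. The inequality in (5.1) holds when $a_*$ is small. ∎

*Proof of Theorem 5.1.*

*Step 1: reduction.* Let $Z\in\mathcal C_2$. Its normal trace is localized and has zero integral. By the Poincaré lemma with compact supports, it equals $\operatorname{div}_\Gamma E$ for a localized tangent field $E$. By (4.3),
$$E=-q_0\sum_i a_i^2\tau_i.$$
Splitting each term into many equal ones, we may assume $|a_i|\le a_*$.

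It thus suffices to treat one localized amplitude $a$ with $|a|\le a_*$. We approximate $Z$ by families in $\mathcal C_2$ with normal trace $y\cdot n+q_0\operatorname{div}_\Gamma(a^2\tau)$.

*Step 2: the expansion.* Indices are now integers. Take $Z_0=Z$, $(U_0,\Pi_0)=(\mathcal U_a,\mathcal P_a)$, and $\Theta_j=0$ for $j<4$. For $j\ge1$, proceed in this order.

1. Determine $\langle U_j^n\rangle$ from the divergence equation.
2. If $j\ge2$, determine $Z_{j-1}$ by (W2), with boundary data $(-\langle U_j^n\rangle(0)n,\,0)$. The flux vanishes by (3.5).
3. Determine $\Theta_j$, and then $(U_j,\Pi_j)$, from the perturbed cell problems of Lemma 5.2. Their sources involve outer terms only up to index $j-1$.

All profiles are supported in $\operatorname{supp}a$, so the traces remain localized. The normal trace is exactly $y\cdot n+\langle U_1^n\rangle(0)$. Since $\partial_z\langle U_1^n\rangle=-\operatorname{div}_\Gamma\langle U_0\rangle$, (5.1) gives
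$$\langle U_1^n\rangle(0)=q_0\operatorname{div}_\Gamma(a^2\tau).$$

*Step 3: stability.* Both $y^a-\varepsilon^{-1}U_0$ and $\theta^a$ are bounded. Integration by parts, Hardy's inequality and (5.1) give

$$|(r\cdot\nabla y^a,r)|\le\tfrac\nu4\|\nabla r\|^2+C\|r\|\|\nabla r\|,\qquad|(r\cdot\nabla\theta^a,\sigma)|\le C\|r\|\|\nabla\sigma\|. \tag{5.2}$$

The $L^2$ energy estimate yields (3.2) uniformly in $\varepsilon$. Apply Lemma 3.2. ∎

## 6. Oscillating potential flows produce any gradient slip on the uncontrolled wall.

**Theorem 6.1.** *Every family in $\mathcal C_3$ is approximable by $\mathcal C_2$.*

*Proof.* Let $Z\in\mathcal C_3$, with associated scalar $\beta$. Fix a disc $\Gamma_1\Subset\Gamma_0$. Choose a smooth $\chi:\Gamma\to[0,1]$ that vanishes near $\overline\Gamma_1$ and equals one outside a compact subset of $\Gamma_0$. Let $\mathcal H$ be the space of harmonic functions $h\in C^\infty(\overline\Omega)$ with $\partial_nh$ supported in $\Gamma_1$.

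For a finite list $h=(h_l)$ of functions on $\Gamma$, define

$$S[h]=-\sum_l\Big(\tfrac18\nabla_\Gamma|\nabla_\Gamma h_l|^2+\tfrac12\Delta_\Gamma h_l\,\nabla_\Gamma h_l\Big)=\tfrac18\nabla_\Gamma\operatorname{tr}\mathsf R-\tfrac12\operatorname{div}_\Gamma\mathsf R, \tag{6.1}$$

where $\mathsf R=\sum_l\nabla_\Gamma h_l\otimes\nabla_\Gamma h_l$.

*Step 1: choice of the potentials.* The traces of $\mathcal H$ are dense in $C^\infty(\Gamma\setminus\overline\Gamma_1)$. Indeed, let a distribution $\mathsf m$, compactly supported in that set, annihilate them. It annihilates constants, so there is a harmonic $w$ with $\partial_nw=\mathsf m$. Green's formula shows that $w$ is constant on $\Gamma_1$, where also $\partial_nw=0$. By unique continuation $w$ is constant, and so $\mathsf m=0$.

If $\mathsf R=a^2\mathrm{Id}$, then (6.1) equals $-\frac{5-d}8\nabla_\Gamma a^2$. Accordingly, put
$$a=k(t)\Big(C-\frac{8\beta}{5-d}\Big)^{1/2},$$
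where $C$ is large and $k$ is transient and equal to one on the time support of $\beta$. For the $2d$ functions $p^{-1}a\cos(px_i)$ and $p^{-1}a\sin(px_i)$ on $\Gamma$, we have

$$\mathsf R=a^2\mathrm{Id}+d\,p^{-2}\nabla_\Gamma a\otimes\nabla_\Gamma a.$$

Take $p$ large. Approximate these functions by finite sums of eigenfunctions of $\Delta_\Gamma$ with transient coefficients, and then apply the density just proved. We obtain transient $\mathcal H$-valued functions $h_l$ for which $\chi(S[h]-\nabla_\Gamma\beta)$ is arbitrarily small in $C^4$. By Remark 3.1, we may therefore assume that

$$y|_\Gamma-S[h]\ \text{ is localized}. \tag{6.2}$$

Take $c=1$ and $\phi=0$. With $\mu_l=2^l(i/\nu)^{1/2}$, $l=1,2,\dots$, set

$$W=\sum_l2^l\cos(4^ls)\nabla h_l,\qquad U_0=-\chi\sum_l2^l\operatorname{Re}\big(e^{i4^ls-\mu_lz}\big)\nabla_\Gamma h_l.$$

The sum $\sum_l2^lz\,e^{-2^lz/\sqrt{2\nu}}$ is bounded independently of $z$ and of the number of terms. Replacing each $h_l$ by $N$ copies of $N^{-1/2}h_l$, and renumbering, leaves $S[h]$ unchanged. For large $N$ we thus have

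$$C_H\sup z|U_0|\le\nu/4. \tag{6.3}$$

*Step 2: the outer equations.* We seek
$$Z^o=(\varepsilon^{-1}W,0)+\sum_{j\ge0}\varepsilon^jZ_j(t,x,s),\qquad\operatorname{div}y_j=0.$$
Write $\equiv$ for equality modulo pairs $(\nabla q,0)$. For a gradient field $Y$, put

$$L_YZ=(Y\cdot\nabla y+y\cdot\nabla Y,\ Y\cdot\nabla\theta).$$

This operator respects $\equiv$, since $L_Y(\nabla q,0)=(\nabla(Y\cdot\nabla q),0)$.

Let $\mathcal N_j$ be the coefficient of $\varepsilon^j$ in the residual of $\sum\varepsilon^iZ_i$ in (1.1), computed at fixed $s$. All terms involving $W$ alone are gradients. The outer equations are therefore

$$\partial_sZ_j+L_WZ_{j-1}+\mathcal N_{j-2}\equiv0, \tag{6.4}$$

where terms with negative indices vanish. In particular $Z_0^\sharp\equiv0$, and the means of (6.4) for $j=0,1$ then hold automatically.

Let $\partial_s^{-1}$ denote the primitive of mean zero, and let $W_1=\partial_s^{-1}W$. The oscillating part of (6.4) at index $j+1$ says

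$$Z_{j+1}^\sharp\equiv-L_{W_1}\langle Z_j\rangle+B_j,\qquad B_j=-\partial_s^{-1}(L_WZ_j^\sharp+\mathcal N_{j-1})^\sharp.$$

Since $W$ is even in $s$ and $W_1$ is odd, $\langle L_WL_{W_1}\rangle=0$. The mean of (6.4) at index $j+2$ thus reduces to

$$\langle\mathcal N_j\rangle+\langle L_WB_j\rangle\equiv0. \tag{6.5}$$

For $j=0$, this is (1.1) for $\langle Z_0\rangle$, and we take $\langle Z_0\rangle=Z$. For $j\ge1$, it is the system linearized at $Z$ for $\langle Z_j\rangle$. Its sources depend only on $Z_j^\sharp$ and earlier terms.

*Step 3: the layer.* Take $\Pi_0=0$ and $\Theta_j=0$ for $j<4$. On $\operatorname{supp}\chi$, both $W$ and $U_0$ are tangential, so (3.4) holds at order zero.

Let $j\ge0$. Suppose that $U_k,\Pi_k$ are known for $k\le j$, and that $Z_k,\Theta_{k+3}$ are known for $k<j$. The next layer equations prescribe $\partial_zU_{j+1}^n$ and the two expressions

$$(\partial_s-\nu\partial_z^2)U_{j+1}+n\,\partial_z\Pi_{j+1}+(y_j^n|_\Gamma+U_{j+1}^n)\partial_zU_0,\qquad(\partial_s-\kappa\partial_z^2)\Theta_{j+3}$$

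in terms of known quantities. Proceed in this order.

1. Find $U_{j+1}^n$. Impose $y_j^n|_\Gamma=-U_{j+1}^n(0)$, adding $y\cdot n$ to the right side when $j=0$.
2. Find $Z_j^\sharp$ from (6.4). Its free gradient is fixed by incompressibility and the normal trace. This Neumann problem is solvable by (3.5), which here holds for each $s$.
3. Find $\langle U_{j+1}^{\tan}\rangle$ and $\langle\Theta_{j+3}\rangle$ by integrating from $z=\infty$.
4. If $j\ge1$, solve (6.5) with boundary data $-(\langle U_{j+1}\rangle,\langle\Theta_{j+3}\rangle)(0)$.
5. Find the oscillating parts of $U_{j+1}^{\tan}$ and $\Theta_{j+3}$ by Lemma A.1(ii), with boundary values $-\chi(y_j^\sharp)^{\tan}$ and $-\chi\theta_j^\sharp$. The normal equation then gives $\Pi_{j+1}$.

By induction, the profiles are supported in $\operatorname{supp}\chi$, and all profiles and all $Z_j^\sharp$ are transient. The normal trace is $(y+\varepsilon^{-1}W)\cdot n$, which has zero flux. Where $\chi=1$, the full trace is $(y+\langle U_1\rangle(0),\theta)$.

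*Step 4: the slip.* Work in the interior of $\{\chi=1\}$. Put $w_l=2^l\nabla_\Gamma h_l$ and $\alpha_l=\operatorname{Re}[e^{i4^ls}(1-e^{-\mu_lz})]$. The leading part of $\varepsilon y^o+U$ is $\sum\alpha_lw_l$. By incompressibility, its normal component at order $\varepsilon$ is
$$y\cdot n-\sum_l\operatorname{div}_\Gamma w_l\int_0^z\alpha_l.$$
Terms linear in $U_0$, and products of distinct frequencies, have mean zero. Hence $\langle U_1^n\rangle=0$ and

$$\nu\partial_z^2\langle U_1^{\tan}\rangle=\sum_l\Big[\big(\langle\alpha_l^2\rangle-\tfrac12\big)\tfrac12\nabla_\Gamma|w_l|^2-\Big\langle\partial_z\alpha_l\int_0^z\alpha_l\Big\rangle w_l\operatorname{div}_\Gamma w_l\Big].$$

Direct integration gives

$$\int_0^\infty z\big(\langle\alpha_l^2\rangle-\tfrac12\big)dz=\frac{\nu}{4\cdot4^l},\qquad\int_0^\infty z\Big\langle\partial_z\alpha_l\int_0^z\alpha_l\Big\rangle dz=-\frac{\nu}{2\cdot4^l}.$$

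Therefore $\langle U_1\rangle(0)=-S[h]$. By (6.2), the new traces are those of the class $\mathcal C_2$.

*Step 5: stability.* By (6.3), the estimates (5.2) hold with $y^a-\varepsilon^{-1}W$ in place of $y^a$. The remaining term in the energy identity is $\varepsilon^{-1}(r\cdot\nabla W,r)$.

Let $r_\flat$ be the projection of $r$ onto the Stokes eigenfunctions with eigenvalue at most $\varepsilon^{-2}$. Then $\|r-r_\flat\|\le\varepsilon\|\nabla r\|$. Test (3.1) with a combination $w$ of these eigenfunctions. Using $\|\nabla w\|\le\varepsilon^{-1}\|w\|$, the bound $|y^a|+\varrho|\nabla y^a|\le C/\varepsilon$ and Hardy's inequality, we find

$$\varepsilon\|\partial_tr_\flat\|\le C(\|\nabla r\|+\|\sigma\|+\|F_1\|).$$

Put $\mathcal E=\varepsilon(r_\flat\cdot\nabla W_1,r_\flat)$, with $s=t/\varepsilon^2$. The bounds on $r-r_\flat$ and $\partial_tr_\flat$ imply

$$|\mathcal E|\le C\varepsilon\|r\|^2,\qquad\big|\mathcal E'-\varepsilon^{-1}(r\cdot\nabla W,r)\big|\le C\|r\|(\|\nabla r\|+\|\sigma\|+\|F_1\|).$$

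Gronwall's inequality for $\frac12\|r\|^2+\frac12\|\sigma\|^2+\mathcal E$ now gives (3.2) uniformly in $\varepsilon$. Apply Lemma 3.2. ∎

## 7. Controllability in the class $\mathcal C_3$ by the return method.

**Theorem 7.1.** *Let $Z^f$ be a smooth free solution on $[t_1,t_2]$. Let $Z_*(\xi)=(y_*,\theta_*)$ be smooth and supported in a fixed compact subset of $\Omega$, with $\operatorname{div}y_*=0$. For small $\delta>0$ there are families in $\mathcal C_3$ on $[t_1,t_2]$, equal to $Z^f$ up to time $t_2-\delta$. Their final states tend to $Z^f(t_2)+Z_*$ in $X$ as $\delta\to0$.*

*Proof.*

*Step 1: a potential flow.* Push a small piece of $\Gamma_0$ outwards to obtain a smooth connected domain $\Omega^*\supset\Omega$. Let $\omega=\Omega^*\setminus\overline\Omega$. Consider the smooth functions $h$ on $\overline{\Omega^*}$ with zero Neumann data and $\Delta h\in C_c^\infty(\omega)$.

Their gradients span $\mathbb R^d$ at every $x\in\Omega^*$. Otherwise, by Green's formula, the Neumann potential of a nonzero dipole at $x$ would be constant on $\omega$. By analyticity it would be constant on $\Omega^*\setminus\{x\}$, which is impossible. Consequently, the orbits of the group generated by these gradient flows are open, and $\Omega^*$ is a single orbit.

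Cover the support of $Z_*$ by finitely many small balls $O_i$. Move each ball in turn into $\omega$, hold it there, and bring it back along the same path. This gives a smooth field $Y(s)=\nabla h(s)$, $0\le s\le1$, with flow $\Phi_s$. We arrange that $Y=0$ and $\Phi_s=\mathrm{id}$ outside $[\frac14,\frac34]$, and that $\Phi_s(O_i)\subset\omega$ on an interval $J_i$.

Let $(p_i)$ be a partition of unity on the support of $Z_*$, subordinate to $(O_i)$. Let $k_i(s)$ pass smoothly from 0 to 1 within $J_i$. Let $k_0(s)$ equal one near $0$ and $1$, and zero on $[\frac14,\frac34]$.

*Step 2: the approximate solution.* Push pairs forward by
$$\Phi_*(m,\vartheta)\circ\Phi=\big((\Phi')^{-\mathsf T}m,\vartheta\big).$$
Since $\nabla Y$ is symmetric, $(\partial_s+L_Y)\Phi_{s*}=\Phi_{s*}\partial_s$.

Let $\chi_\delta$ and $\chi_\delta^*$ be cutoffs of width $\sqrt\delta$ in the distance to $\Gamma$ and to $\partial\Omega^*$, equal to one near these boundaries. Extend $\theta_b$ smoothly to $\mathbb R^d$. With $s=(t-t_2+\delta)/\delta$, define on $\Omega$

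$$(m,\theta^a)=k_0\chi_\delta Z^f+\Phi_{s*}\Big[(1-\chi_\delta)Z^f+\sum_{i\ge1}k_ip_iZ_*\Big]+(1-k_0)(0,\chi_\delta^*\theta_b),$$

$$y^a=\delta^{-1}Y+Pm.$$

The bracket is extended by zero to $\Omega^*$ before it is pushed forward.

We have $Z^a=Z^f$ near $s=0$ and $Z^a=Z^f+Z_*$ near $s=1$. Write $Pm=m-\nabla q$, with $q$ of mean zero. On $\Gamma\cap\partial\Omega^*$ we have $m=0$, so there
$$y^a=\nabla_\Gamma(\delta^{-1}h-q),\qquad\theta^a=\theta_b.$$
The traces are thus those of the class $\mathcal C_3$.

Since $y^f|_\Gamma=0$, we have

$$\|m\|_{W^{1,\infty}}\le C,\qquad\|m\|_{H^2}\le C\delta^{-1/4},\qquad\|\chi_\delta y^f\|\le C\delta^{3/4}.$$

The projection $P$ is bounded on $H^2$ and on $W^{1,4}\subset L^\infty$. For the temperature,

$$\|\nabla\theta^a\|_{L^\infty}\le C\delta^{-1/2},\qquad\|\theta^a\|_{H^2}\le C\delta^{-3/4}.$$

Also $|Y\cdot\nabla\chi_\delta^*|\le C$, because $Y$ is tangent to $\partial\Omega^*$.

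Now insert $Z^a$ into (1.1). The terms in $Y$ alone are gradients, and so are $\partial_t\nabla q$ and the velocity part of $L_Y(\nabla q,0)$. The terms containing $k_i'$, $i\ge1$, vanish in $\Omega$, and $k_0Y=0$. With a suitable pressure, the residuals therefore satisfy

$$\|R_1(t)\|\le C\delta^{-1/4},\qquad\|R_2(t)\|\le C\delta^{-3/4}.$$

*Step 3: the error.* Let $Z$ be the local smooth solution with the initial and boundary values of $Z^a$, and put $(r,\sigma)=Z-Z^a$. Set $\mathsf E=\|r\|^2+\delta\|\sigma\|^2$ and $\mathsf N=\|\nabla r\|^2$. The energy estimates give

$$\mathsf E'+\nu\mathsf N\le C\delta^{-1}\mathsf E+C\delta^{1/2}.$$

The time interval has length $\delta$. Hence, as long as the solution exists,

$$\sup\mathsf E+\int\mathsf N\,dt\le C\delta^{3/2}. \tag{7.1}$$

Testing the velocity equation with $Ar$ gives

$$\mathsf N'\le C\big(1+\delta^{-2}\|Y(s)\|_{C^1}^2\big)\mathsf N+C\mathsf N^3+C\delta^{-1/2}. \tag{7.2}$$

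While $\mathsf N\le\delta^{-3/4}$, (7.1) and (7.2) imply $\mathsf N\le C\delta^{-1/2}$. For small $\delta$ this bound therefore persists, and the solution is smooth up to $t_2$. It also follows that $\int\mathsf N^3dt\le C\delta^{1/2}$.

By (7.1), $\mathsf N\le C\delta^{1/2}$ at some time with $s>\frac34$. From that time on $Y=0$, so (7.2) gives $\mathsf N(t_2)\le C\delta^{1/2}$. Finally, $\|\sigma(t_2)\|^2\le C\delta^{1/2}$ by (7.1). ∎

## 8. Proof of Theorems 2.1 and 2.2.

Both theorems follow from a version with parameters.

**Theorem 8.1.** *Let $Z^{\rm in}\in X$ and $T,\eta>0$, and let $Z^{\rm fin}:\mathcal K\to X$ be continuous. There are admissible controls $v_\xi$ whose solutions $Z_\xi$ are smooth on $(0,T]$, such that $\xi\mapsto Z_\xi(T)$ is continuous and $\|Z_\xi(T)-Z^{\rm fin}(\xi)\|_X<\eta$.*

*Proof.* Divide $[0,T]$ into intervals shorter than the existence time in (W1) for data of norm at most $1+\|Z^{\rm in}\|_X$. Choose $t_0>0$ inside the first interval. On each interval we follow the free solution and apply Theorem 7.1 at its end.

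The pairs $Z_*$ allowed in Theorem 7.1 are dense in $X$. On every interval but the last, we can thus bring the state into the unit ball, independently of $\xi$. On the last interval, we take $Z_*(\xi)$ uniformly close to $Z^{\rm fin}(\xi)-Z^f(T)$, using a partition of unity on $\mathcal K$.

The solution is free near each junction, so the pieces join smoothly into a family in $\mathcal C_3$. Theorems 6.1, 5.1 and 4.1, applied in that order, approximate it by a family in $\mathcal C_0$. This family is free near $t_0$, and we prolong it by the free solution on $[0,t_0]$. ∎

*Proof of Theorem 2.1.* Let $\mathcal K$ be the ball of radius $\eta/2$ in the range of $Q$. Theorem 8.1 gives $Z_\xi(T)=Z^{\rm fin}+\xi+E(\xi)$, with $E$ continuous and arbitrarily small. By Brouwer's theorem, $\xi=-QE(\xi)$ for some $\xi\in\mathcal K$. The control $v_\xi$ has the required properties. ∎

*Proof of Theorem 2.2.*

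*Step 1: the strong stable manifold.* The free time-one map is defined and $C^1$ near $Z_e$ in $X$. Write it as $Z_e+w\mapsto Z_e+Lw+H(w)$, with $H(0)=0$ and $H'(0)=0$. The operator $L$ is compact by parabolic smoothing.

Increase $\gamma$ so that no eigenvalue of $L$ has modulus $e^{-\gamma}$. Let $P_s$ and $P_u$ be the spectral projections for the inside and the outside of that circle. The range of $P_u$ is finite-dimensional, and $L$ is invertible on it.

For small $w\in P_sX$, consider the Lyapunov–Perron equation

$$w_k=L^kw+\sum_{0\le j<k}L^{k-1-j}P_sH(w_j)-\sum_{j\ge k}L^{k-1-j}P_uH(w_j),\qquad k\ge0.$$

Its right side is a contraction on a small ball for the norm $\sup_ke^{\gamma k}\|w_k\|_X$. The solution is an orbit of the time-one map. Its initial point is $w+\Psi(w)$, where $\Psi$ is Lipschitz, takes values in $P_uX$, and vanishes at zero. The free flow is Lipschitz near $Z_e$ for times in $[0,1]$. Hence the free solution from $Z_e+w+\Psi(w)$ is global and converges to $Z_e$ at rate $\gamma$.

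*Step 2: reaching it exactly.* Let $\mathcal K$ be the unit ball of $P_uX$. Theorem 8.1 gives $Z_\xi(T)=Z_e+\xi+E(\xi)$, with $E$ continuous and arbitrarily small. The map
$$\xi\longmapsto\Psi(P_sE(\xi))-P_uE(\xi)$$
then sends $\mathcal K$ into itself and has a fixed point. At that point, $Z_\xi(T)=Z_e+w+\Psi(w)$ with $w=P_sE(\xi)$. Step 1 completes the proof. ∎

## Appendix A. The linear cell problems.

Let $H^m_k$ be the space of functions $U$ with $(1+z)^kU\in H^m(\mathbb T\times\mathbb R_+)$, and let $\mathcal S=\bigcap_{m,k\ge0}H^m_k$. In the frame $(\tau,n,b)$ the cell problems have constant coefficients. Thus $\xi,t,x'$ are only parameters.

**Lemma A.1.**

(i) *If $|\tau|=1$, the problems (3.6) have unique solutions in $\mathcal S$, depending continuously on data in $\mathcal S$. When $F_0=0$, the maps $\mathcal R:F_1\mapsto U$ and $F_2\mapsto\Theta$ are bounded from $H^m_{k+2}$ to $H^{m+2}_k$.*

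(ii) *The equation $(\partial_s-\nu\partial_z^2)u=F\in\mathcal S$, with smooth prescribed $u^\sharp(0)$, has a unique solution in $\mathcal S$, depending continuously on the data.*

*Proof.* The means decouple from the oscillating parts. They are found by at most two integrations from $z=\infty$. By Hardy's inequality, each integration costs one power of the weight.

For the oscillating parts in (i), Poincaré's inequality in $s$ makes the problems coercive in $H^1$, since $c\partial_s$ is skew. The Lax–Milgram theorem and elliptic regularity for the Stokes and Laplace operators give the unweighted estimates. Multiplication by $1+z$ preserves the zero mean and produces only commutators of lower order. Induction on $k$ gives the weighted estimates.

In (ii), the Fourier mode $j\ne0$ solves $(ij-\nu\partial_z^2)u_j=F_j$. Its Dirichlet Green kernel is bounded by $Ce^{-|z-z'|/\sqrt{2\nu}}$, uniformly in $j$, and the homogeneous solution decays at least as fast. Derivatives in $z$ are recovered from the equation. ∎

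## Appendix B. Proof of Lemma 4.2: thermal waves generate slip in every direction.

*Step 1: a formula for the slip.* The Laplace transform of $G$ is
$$\widehat G(p)=\frac1{(p+1)(p+\lambda)(p+\mu)}.$$
Put

$$J=\int_0^\infty(G'+G)\bar G\,dz,\qquad K=(\bar\lambda+\bar\mu)(\bar\lambda+1)\widehat G''(\bar\lambda).$$

Inserting (4.1) into (4.2) gives $S=\Sigma/(2\nu^3|\lambda+\mu|^2|\lambda+1|^2)$, where

$$\Sigma=-|\zeta|^2(\operatorname{Im}J)\,\tau-e_b\operatorname{Im}\big((1+\lambda)\bar\zeta J\big)\,b-\frac\nu{2\kappa}\operatorname{Im}(\zeta K)\,\mathbf e^{\tan}. \tag{B.1}$$

We have $\operatorname{Re}J=\int|G|^2>0$. By Plancherel's theorem,

$$\operatorname{Im}J=\frac1{2\pi}\int_{\mathbb R}k|\widehat G(ik)|^2dk<0,$$

because $|\widehat G(ik)|<|\widehat G(-ik)|$ for $k>0$.

Since $G'+G=(e^{-\lambda z}-e^{-\mu z})/(\mu-\lambda)$, we also have the explicit formulas

$$\bar J=\frac{\widehat G(\bar\lambda)-\widehat G(\bar\mu)}{\bar\mu-\bar\lambda},\qquad K=(\bar\lambda+\bar\mu)k_2k_3\big[(k_1+k_2+k_3)^2+k_1^2+k_2^2+k_3^2\big]. \tag{B.2}$$

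Here $k_1,k_2,k_3$ are the reciprocals of $\bar\lambda+1$, $\bar\lambda+\mu$ and $\bar\lambda+\lambda$. The quotient is read as a limit when $\lambda=\mu$.

If $\mathbf e^{\tan}=0$, then $\Sigma$ is a positive multiple of $\tau$ for every $\tau$, and the lemma follows. Assume from now on that $\mathbf e^{\tan}\ne0$.

*Step 2: the directions $\pm\mathbf e^{\tan}$.* Take $\tau=\pm\mathbf e^{\tan}/|\mathbf e^{\tan}|$. Then $\Sigma=\Sigma_\tau\tau$, with

$$\Sigma_\tau=-|\zeta|^2\operatorname{Im}J-\frac{\nu e_\tau}{2\kappa}\operatorname{Im}(\zeta K).$$

It suffices to find $c$ for which $\Sigma_\tau$ has the same nonzero sign for both choices of $\tau$.

Put $\rho=\sqrt{\kappa/\nu}$, $\ell=\sqrt{c/\kappa}$ and $x=(1+i\rho)^{-1}$. As $c\to\infty$, we have $\lambda/\ell\to e^{i\pi/4}$ and $\mu/\ell\to\rho e^{i\pi/4}$. By (B.2),

$$\ell^4J\to\frac{(1-i)(1+\rho+\rho^2-i\rho)}{2\rho^2(1+\rho^2)},\qquad
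\ell^2\lambda K\to-(1+\rho)\Big[\frac{1-5i}2x+(1-2i)x^2+(1-i)x^3\Big].$$

The imaginary parts of these limits are, respectively,

$$-\frac{(1+\rho)^2}{2\rho^2(1+\rho^2)}\qquad\text{and}\qquad\frac{(1+\rho)^2(11+4\rho^2+\rho^4)}{2(1+\rho^2)^3}.$$

Hence, for both choices of $\tau$,

$$\ell^2\Sigma_\tau\longrightarrow|\mathbf e^{\tan}|^2\,\frac{(1+\rho)^2(\rho^4-9)}{4\rho^2(1+\rho^2)^3}.$$

This settles every case except $\kappa=3\nu$.

If $\kappa=3\nu$, take $c=15\kappa/8$. Then $\lambda=(5+3i)/4$ and $\mu^2=1+45i/8$. To four decimal places,

$$\mu=1.8321+1.5351i,\qquad\widehat G(\bar\lambda)=0.0529+0.0038i,\qquad\widehat G(\bar\mu)=0.0196+0.0181i,$$

and (B.2) gives

$$J=0.0320-0.0187i,\qquad K=0.5577-0.5454i.$$

We use only the bounds $-\operatorname{Im}J>0.018$, $\operatorname{Im}K<-0.54$ and $|\operatorname{Re}K|<0.56$. Write $\zeta=\zeta_1+i\zeta_2$, so that $\zeta_1=\frac54e_\tau\ne0$. Then

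$$\Sigma_\tau=-|\zeta|^2\operatorname{Im}J-\tfrac2{15}\zeta_1\operatorname{Im}(\zeta K)\ge0.09\,\zeta_1^2-0.075\,|\zeta_1\zeta_2|+0.018\,\zeta_2^2>0,$$

since $0.075^2<4(0.09)(0.018)$. The cone therefore always contains the line $\mathbb R\mathbf e^{\tan}$. This proves the lemma for $d=2$.

*Step 3: the transverse direction for $d=3$.* The vector $\mathbf e^\perp=\mathbf e\times n=e_b\tau-e_\tau b$ does not depend on $\tau$ and is orthogonal to $\mathbf e^{\tan}$. It remains to show that $\Sigma\cdot\mathbf e^\perp$ takes both signs.

If $e_n\ne0$, choose $\tau$ with $e_\tau=0$. By (B.1),
$$\Sigma\cdot\mathbf e^\perp=-e_be_n^2\operatorname{Im}J\ne0.$$

If $e_n=0$, choose $\tau$ with $e_\tau e_b\ne0$. Then $\zeta=\lambda e_\tau$, and (B.1) gives
$$\Sigma\cdot\mathbf e^\perp=e_be_\tau^2\operatorname{Im}(\bar\lambda J).$$
This is nonzero, because $\operatorname{Im}(\bar\lambda J)=\operatorname{Re}\lambda\operatorname{Im}J-\operatorname{Im}\lambda\operatorname{Re}J<0$.

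In both cases, replacing $\tau$ by $-\tau$ reverses the sign. A convex cone in a plane that contains a line and a vector on each side of that line is the whole plane. ∎
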